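\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\kk{\Bbbk}
\def\R{\mathcal{R}}
\def\K{\mathcal{K}}
\def\N{\mathcal{N}}
\def\mm{\mathfrak{m}}
\def\xpi{\overline{X_\pi}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Lie}{Lie}

\title{Matrix Schubert varieties and the universality of their Hilbert--Samuel polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a point of a Schubert variety, or of a matrix Schubert variety, one would like combinatorial rules for its multiplicity and for the $h$-polynomial of its local ring. We show that these invariants are universal. The number of complex solutions of any zero-dimensional system of integer polynomials is a rational linear combination of polynomially many Schubert multiplicities. The Hilbert polynomial of any projective scheme defined over $\mathbb{Z}$ is obtained in the same way from Hilbert--Samuel polynomials. In both cases the permutations and the coefficients are computed in polynomial time. We deduce that the $h$-polynomials can have doubly exponential degree and negative coefficients, which disproves the nonnegativity and semicontinuity conjectures of Li and Yong.
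\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the singularities of matrix Schubert varieties and show that their numerical invariants are as complicated as those of arbitrary schemes. The matrix Schubert variety $\xpi$ of Fulton \cite{Ful} is well understood at the origin. Knutson and Miller \cite{KM} read its Hilbert series from a subword complex. When $\pi=1\pi'$ with $\pi'$ dominant, Escobar and M\'esz\'aros \cite{EM} showed that $\xpi$ is toric up to an affine factor, and described it by a triangulated root polytope. At the permutation matrices, $\xpi$ has the singularities of a Schubert variety $X_w$ in the flag variety at its torus fixed points $v$. There no such description is known. It is a long-standing problem to find a combinatorial rule for the multiplicity $\mult_v(X_w)$, see \cite[Problem 7.47]{WY23}, and more generally for the $h$-polynomial $H_{v,w}(q)$ of the local ring. Formulas are known for Grassmannians \cite{LW}, for covexillary $w$ \cite{LY12,LY11}, and at cominuscule points \cite{GK}. Li and Yong \cite[Conjecture 1.1]{LY11} conjectured that the coefficients of $H_{v,w}(q)$ are nonnegative and upper semicontinuous in $v$, like those of Kazhdan--Lusztig polynomials. For $v<w$ in $S_n$ with $n\le 7$ they verified nonnegativity and the bound $\deg H_{v,w}\le(\ell(w)-\ell(v)-1)/2$.

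We prove three results. First, the Euler characteristic of any complex affine variety defined over $\mathbb{Z}$ equals a sum $\sum_a\rho_a\mult_{v_a}(X_{w_a})$, where the rational numbers $\rho_a$ and the permutations $v_a,w_a$ are computed from the equations in polynomial time (Theorem \ref{thm:mult}). So any rule for Schubert multiplicities over $\mathbb{C}$ would count the solutions of all polynomial systems. Second, Hilbert polynomials of arbitrary projective schemes over $\mathbb{Z}$ are expressed in the same way through Hilbert--Samuel polynomials of Schubert varieties (Theorem \ref{thm:hilb}), which are therefore $\mathsf{PSPACE}$-hard to compute. Third, there is an $\epsilon>0$ such that over every field, for all large $n$, some $H_{v,w}(q)$ with $v,w\in S_n$ has a negative coefficient and degree at least $2^{2^{n^\epsilon}}$ (Theorem \ref{thm:neg}). All of this happens already when $\pi$ is a direct sum of two dominant permutations. The permutations we produce are very large, and we do not determine the smallest counterexample.

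We encode arithmetic by points and lines, following von Staudt and Mn\"ev \cite{Mn}. Such encodings ordinarily describe only an open subset of a space, whereas a multiplicity depends on the whole tangent cone. The main new point is that one can pass from the whole cone to the open subset exactly, by varying the permutations and extrapolating.

The paper is organized as follows. In Section \ref{sec:schub} we show that certain $K$-polynomials attached to Bott--Samelson equations are $h$-polynomials of Schubert varieties. In Section \ref{sec:net} we describe these equations locally by networks. In Section \ref{sec:univ} we build a network for each homogeneous ideal and prove the universality theorem, Theorem \ref{thm:main}. Finally, in Section \ref{sec:rules} we deduce the three results above.

\section{Schubert singularities and $K$-polynomials}\label{sec:schub}

In this section we attach a Laurent polynomial $h_f(q)$ to every graded system of equations $f$. In Theorem \ref{thm:bs} we identify it with some $H_{v,w}(q)$ for a special family of systems. We work over an arbitrary field $\kk$.

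\subsection{Background on matrix Schubert varieties}
We identify $\pi\in S_n$ with the matrix having ones in the positions $(\pi(j),j)$. Let $B_+$ and $B_-$ be the groups of invertible upper and lower triangular matrices. The {\bf matrix Schubert variety} $\xpi=\overline{B_-\pi B_+}$ has codimension $\ell(\pi)$. Its prime ideal is generated by the minors that bound the ranks of the north-west submatrices indexed by the essential set of $\pi$ \cite{Ful}. A permutation is {\bf dominant} if its diagram is a partition. Every partition whose boxes $(i,j)$ satisfy $i+j\le n$ is the diagram of a dominant permutation in $S_n$.

Let $w=w_0\pi$ and $X_w=\overline{B_+wB_+}/B_+$. For $v\le w$, consider the affine space of matrices that have the ones of $v$, and zeros above and to the right of these ones. The {\bf Kazhdan--Lusztig variety} $\N_{v,w}$ consists of those $M$ in this space with $w_0M\in\xpi$. It has codimension $\ell(\pi)$ and is cut out as a scheme by the same minors. Up to smooth factors it is a neighborhood of $v$ in $X_w$, and of $w_0v$ in $\xpi$; see \cite{WY08}.

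\begin{definition}
Let $\mm$ be the maximal ideal of $v$ in $\N_{v,w}$ and let $d=\dim\N_{v,w}$. The {\bf $h$-polynomial} and the {\bf Hilbert--Samuel coefficients} are given by
\[
\sum_{j\ge0}\dim(\mm^j/\mm^{j+1})\,q^j=\frac{H_{v,w}(q)}{(1-q)^d},\qquad H_{v,w}(q)=\sum_{k\ge0}e_k(v,w)(q-1)^k .
\]
\end{definition}

Thus $e_0(v,w)=\mult_v(X_w)$, and the Hilbert--Samuel polynomial is $\sum_{k\le d}(-1)^ke_k(v,w)\binom{j+d-k}{d-k}$.

\subsection{$K$-polynomials of systems}
Let $S$ be a polynomial ring graded by a lattice. We allow variables of degree zero and degrees of opposite signs. A $\kk$-point is {\bf fixed} if its coordinates of nonzero degree vanish. A map is {\bf equivariant} if it respects the gradings. It may be defined only where some function of degree zero is invertible.

A finitely generated graded $S$-module $M$ has a finite graded free resolution. Its {\bf $K$-polynomial} $\K(M)$ is the alternating sum of the characters $\ch=\sum q^{\deg}$ of the generators of the free modules \cite[Chapter 8]{MS}. It is compatible with coarsening the grading. We need three standard facts.

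\begin{itemize}
\item[(K1)] At any fixed point $\xi$ we have $\K(M)=\sum_i(-1)^i\ch\operatorname{Tor}_i^S(M,\kk(\xi))$. So $\K(M)$ depends only on the germ of $M$ at $\xi$, and it is preserved by pullback along an equivariant map of affine spaces that is flat at a fixed point.
\item[(K2)] Let $A$ and $A'$ be graded quotients of polynomial rings with equally many variables of degree zero. Suppose some equivariant map $\Spec A\to\Spec A'$ is \'etale at a fixed point. Then $\K(A)/\prod_x(1-q^{\deg x})$, with $x$ running over the variables of nonzero degree, is the same for $A$ and $A'$.
\item[(K3)] For a $\mathbb{Z}$-grading, $(1-q)^{\operatorname{codim}M}$ divides $\K(M)$.
\end{itemize}

For (K2), degenerate $A$ to its tangent cone at the fixed point, whose ideal we call $\mm$. This shows that $\K(A)$ is the value at $y=1$ of $\prod_x(1-yq^{\deg x})\sum_jy^j\ch(\mm^j/\mm^{j+1})$, where now $x$ runs over all variables. The sum and the number of factors $1-y$ are the same for $A'$.

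\begin{definition}
A {\bf system} is a list $f=(f_1,\dots,f_c)$ of homogeneous elements of $S$ with assigned degrees. Let $t$ be a new variable of degree $\tau$, and let
\[
\R(f)=S[t,\,f_1/t,\dots,f_c/t]
\]
be the extended Rees algebra. We write $\K_f$ for its $K$-polynomial over $S[t,u_1,\dots,u_c]$, where $u_i\mapsto f_i/t$.
\end{definition}

Let $I=(f_1,\dots,f_c)$. The element $t$ is a nonzerodivisor and $\R(f)/(t)=\bigoplus_jI^j/I^{j+1}$. If $\tau$ is independent of the other degrees, we get
\begin{equation}\label{eq:Z}
Z_f:=\frac{\K_f}{\prod_i(1-q^{\deg f_i-\tau})}=\sum_{j\ge0}q^{-j\tau}\,\K(I^j/I^{j+1}).
\end{equation}
The same formula holds if $S$ is positively graded and $\tau=-1$.

\begin{definition}
A system $f$ in $S$ {\bf reduces} to a system $f'$ in $S'$ if there is an equivariant map $\Spec S\to\Spec S'[\eta_1,\dots,\eta_e]$, smooth at a fixed point, near which the ideal $(f',\eta_1,\dots,\eta_e)$ pulls back to $(f)$.
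\end{definition}

\begin{lemma}\label{lem:red}
If $f$ reduces to $f'$, then $Z_f=Z_{f'}\prod_i(1-q^{\deg\eta_i})/(1-q^{\deg\eta_i-\tau})$.
\end{lemma}

\begin{proof}
By (K1) and \eqref{eq:Z} we may assume that $S=S'[\eta]$ and $f=(f',\eta)$. The associated graded ring of $f$ is then that of $f'$ with the free variables $\eta_i/t$ adjoined. These give the denominators. The $\eta_i$ act by zero, which gives the numerators.
\end{proof}

Now suppose all degrees, including $\tau$, are integers. Since $\R(f)$ has codimension $c$, (K3) lets us define
\[
h_f(q)=\frac{\K_f(q)}{(1-q)^c}=\sum_{k\ge0}e_k(f)(q-1)^k .
\]
Put $[a]=(1-q^a)/(1-q)$. We make two observations.

\begin{itemize}
\item[(E1)] If $h_{f'}(q)=h_f(q)\prod[a]^{\pm1}$ for nonzero integers $a$, then $e_k(f')$ is an explicit rational linear combination of $e_0(f),\dots,e_k(f)$. The same holds if $f'$ is $f$ with all degrees negated.
\item[(E2)] If all degrees are affine functions of an integer $\mu$, then $e_k(f)$ is a polynomial in $\mu$ of degree at most $c+k$. Indeed, the coefficient of $(q-1)^{c+k}$ in $q^a$ is $\binom{a}{c+k}$.
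\end{itemize}

\subsection{Bott--Samelson systems}
Let $\mathfrak{p}_i$ be the space of $m\times m$ matrices that vanish below the diagonal, except possibly in position $(i+1,i)$.

\begin{definition}
Given a word $(i_1,\dots,i_l)$, let $h_j$ be a matrix of variables in $\mathfrak{p}_{i_j}$. The {\bf Bott--Samelson system} of the word consists of the $\binom m2$ entries of $h_l\cdots h_1$ below the diagonal. We grade it by $\deg (h_j)_{ab}=\omega_j(a)-\omega_{j-1}(b)$. Integer weights $\omega_j(a)$ are {\bf admissible} if
\[
0\le\omega_0(m)<\dots<\omega_0(1)<\omega_1(m)<\dots<\omega_1(1)<\dots<\omega_l(m)<\dots<\omega_l(1).
\]
\end{definition}

\begin{theorem}\label{thm:bs}
Let $f$ be a Bott--Samelson system with admissible weights, and let $\tau=-1$. Then $h_f(q)=H_{v,w}(q)$ for explicit $v\le w$ in $S_n$, with $n\le(\omega_l(1)+1)(m+1)m^2$. The permutation $w_0w$ is a direct sum of two dominant permutations.
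\end{theorem}

The construction resembles Zelevinsky's block matrices for quiver loci \cite{Zel}. We first define a directed graph. Its vertices are grouped into {\bf cells} $(\lambda,a)$, with {\bf layer} $0\le\lambda\le\omega_l(1)$ and {\bf index} $1\le a\le m+1$. For $a\le m$, the cell $(\omega_j(a),a)$ has a single vertex, the {\bf gate} $g_{j,a}$. Every other cell has $m^2$ vertices. The gates $g_{0,a}$ are the {\bf sources} and the gates $g_{l,a}$ are the {\bf sinks}. Order the $n$ vertices by refining the lexicographic order of the cells.

A vertex of $(\lambda,a)$ {\bf reaches} all vertices in the cells up to $(\lambda+1,a)$. If $(\lambda,a)=(\omega_{j-1}(1),i_j)$ for some $j$, it also reaches those of $(\lambda+1,a+1)$. There is an edge $x\to y$ if $x<y$, $x$ reaches $y$, $x$ is not a sink, and $y$ is not a source. Attach a variable $N_{yx}$ to each edge, and to each path the product of its variables. Let $F_{ab}$ be the sum of all paths from $g_{0,b}$ to $g_{l,a}$.

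\begin{lemma}\label{lem:KL}
The scheme $\{F_{ab}=0: a>b\}$ is a Kazhdan--Lusztig variety $\N_{v,w}$, with $v$ at the origin and $w_0w$ a direct sum of two dominant permutations. It has codimension $\binom m2$ in the space of edge variables.
\end{lemma}

\begin{proof}
Label the rows and the columns of an $n\times n$ matrix by the vertices. List the rows as $g_{0,1},\dots,g_{0,m}$, followed by the other vertices in order. List the columns as the non-sinks in order, followed by $g_{l,1},\dots,g_{l,m}$. Let $v$ have its ones in the positions $(x,x)$. In the affine space containing $\N_{v,w}$, the entry $(y,x)$ is free when $x$ precedes $y$ in both lists. The two lists order the sources oppositely, and likewise the sinks. So this happens exactly when $x<y$, $x$ is not a sink, and $y$ is not a source.

Let $D$ be the set of free positions $(y,x)$ such that $x$ does not reach $y$. Reach is monotone, so $D$ is a partition placed in the south-west corner. For $(y,x)\in D$, a whole cell of index $m+1$ lies between $x$ and $y$. Hence the rows from $y$ on and the columns up to $x$ number at most $n-m$ in total. After reversing the rows, $D$ is therefore the diagram of a dominant $\pi'\in S_{n-m}$. Let $\pi$ be the direct sum of $\pi'$ and the longest element of $S_m$, and let $w=w_0\pi$. Then $\ell(\pi)=|D|+\binom m2$.

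The essential conditions coming from $\pi'$ say that $M$ vanishes on $D$. In the vertex labelling this means $M=1-N$. The remaining conditions say, for $0<i<m$, that deleting the first $m-i$ rows and the last $i$ columns of $M$ leaves a matrix of rank at most $n-m$. That matrix has the same cokernel as the block of $M^{-1}$ in the last $i$ rows and first $m-i$ columns. Comparing Fitting ideals, its minors of size $n-m+1$ generate the same ideal as the entries of this block. Since $M^{-1}=\sum N^r$, these entries are the $F_{ab}$ with $a>m-i\ge b$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:bs}.}
Each edge raises the layer by $0$ or $1$. Call a path {\bf direct} if all its edges raise the layer. The part of $F_{ab}$ of the lowest possible degree $d_{ab}=\omega_l(a)-\omega_0(b)$ is the sum of the direct paths. Along a direct path the index weakly decreases, except for a possible step from $i_j$ to $i_j+1$ on leaving layer $\omega_{j-1}(1)$.

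A direct path from a source to a sink meets a gate $g_{j,a}$ for each $0<j<l$. Indeed, its index at layer $\omega_j(a)$ is a weakly increasing function of $a$ from $[m]$ to $[m]$, and such a function has a fixed point. Let $(P_j)_{ab}$ be the sum of the direct paths from $g_{j-1,b}$ to $g_{j,a}$ that meet no other gate $g_{j,a'}$. Then $P_j\in\mathfrak{p}_{i_j}$, and $(P_j)_{ab}$ is homogeneous of degree $\omega_j(a)-\omega_{j-1}(b)$. Cutting each direct path at the first gate $g_{j,a}$ it meets, for every $j$, we obtain
\[
F_{ab}(tN)=t^{d_{ab}}\big((P_l\cdots P_1)_{ab}-t\,G_{ab}(N,t)\big)
\]
for a polynomial $G_{ab}$. Here $-G_{ab}(N,0)$ is the sum of the paths with exactly one edge inside a layer. Define $\phi:\kk[h,t,u]\to\kk[N,t]$ by $h_j\mapsto P_j$, $t\mapsto t$ and $u_{ab}\mapsto G_{ab}$. It respects degrees when the edge variables have degree $1$.

We claim that $\phi$ is flat at the origin. For each variable $(h_j)_{ab}$ choose a direct path from $g_{j-1,b}$ to $g_{j,a}$ that has index $b$ up to layer $\omega_{j-1}(1)$ and index $a$ afterwards. For each $a>b$ choose a path of length $d_{ab}+1$ from $g_{0,b}$ to $g_{l,a}$ whose interior vertices have index $m+1$ and whose first edge lies inside a layer. The cells are large enough for these paths to have disjoint interiors, containing no gates. Set $t$ and all edges outside these paths to zero. Then the entries of the $P_j$ and the $G_{ab}$ become, up to sign, monomials in disjoint sets of variables. So these elements together with $t$ form a regular sequence at the origin, which proves the claim.

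Now $\R(f)$ is the quotient of $\kk[h,t,u]$ by the $t$-saturation of $(f_{ab}-tu_{ab})$. The extended Rees algebra of the maximal ideal $\mm$ of $\N_{v,w}$ is the quotient of $\kk[N,t]$ by the $t$-saturation of $(F_{ab}(tN))$. Saturation commutes with flat base change, so by (K1) the two algebras have the same $K$-polynomial. Setting $t=0$, we see that $\K_f$ is the $K$-polynomial of $\bigoplus\mm^j/\mm^{j+1}$ over $\kk[N]$. By Lemma \ref{lem:KL} the latter is $(1-q)^{\binom m2}H_{v,w}(q)$. \qed

\section{Understanding Bott--Samelson systems through networks}\label{sec:net}

This section gives two ways of constructing systems to which Bott--Samelson systems reduce. We use arrangements with crossings and contacts, which are familiar from subword complexes \cite{PP}. Their relation to fibers of Bott--Samelson maps goes back to \cite{Esc}.

\subsection{Networks and their equations}

\begin{definition}
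A {\bf network} is a totally ordered set of {\bf strands}, with a sequence of moves that ends in the initial order. A move acts on two adjacent strands. It is either a {\bf crossing}, which exchanges them, or a {\bf contact}, which does not.

If $a$ is the lower and $b$ the upper strand after the move, the move carries an {\bf arrow} $a\to b$, a new variable $z$, and the matrix $1+zE_{ba}$. The first crossing of each pair of strands is an exception: it carries no variable and the identity matrix. Let $g=g_1\cdots g_l$ be the product of the matrices in the order of the moves. The {\bf system of the network} consists of the entries $g_{ba}$ with $a$ initially below $b$.
\end{definition}

Thus $g_{ba}$ is a sum over the paths of arrows from $a$ to $b$ that run backwards in time. We give each strand an independent weight $\omega(a)$, and an arrow $a\to b$ the degree $\omega(b)-\omega(a)$. We call such a difference, with $a\neq b$, a {\bf root}. We write $\mathbf{e}_a$ for the basis vector of the strand $a$.

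\begin{lemma}\label{lem:net}
For a network with $m$ strands and $l$ moves, with system $f'$, there is a Bott--Samelson system $f$ with the same $m$ and $l$ such that $Z_f=Z_{f'}$. Each of its weight vectors $\omega_j$ lists the weights of the strands in their order at some time.
\end{lemma}

\begin{proof}
Let $B_j$ be the group of invertible matrices that are upper triangular for the order after move $j$. Let $\mathfrak{q}_j$ be spanned by $\Lie B_j$ and the matrix unit of move $j$. It contains $\Lie B_{j-1}$. Listing rows in the order before the move and columns in the order after it turns $\mathfrak{q}_j$ into some $\mathfrak{p}_i$. So the entries of $h_1\cdots h_l$ below the diagonal, for $h_j\in\mathfrak{q}_j$, form a Bott--Samelson system $f$, numbered in reverse. The point $h_1=\dots=h_l=1$ is fixed.

Let $u=1+\sum\gamma_{ab}E_{ab}\in B_0$, summed over the pairs that cross and have $a$ initially below $b$. For $b_j\in B_j$ put
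\[
h_1=ug_1b_1,\qquad h_j=b_{j-1}^{-1}g_jb_j\quad(j>1).
\]
Then $h_1\cdots h_l=ugb_l$ with $u,b_l\in B_0$, so $(f)$ pulls back to $(f')$. By (K1) it suffices to show that this parametrization is \'etale at the point where all its factors are the identity.

Fix a position $(a,b)$. For each $j$ with $E_{ab}\in\mathfrak{q}_j$, let $\delta_j$ be the corresponding tangent vector, and put $\delta_{l+1}=0$. If $E_{ab}\in\Lie B_j$, then varying $b_j$ gives $\delta_j-\delta_{j+1}$. Otherwise $E_{ab}$ is the matrix unit of move $j$, and its variable gives $\delta_j$, unless the move is a first crossing. In that case $E_{ab}\in\Lie B_0\cap\dots\cap\Lie B_{j-1}$, and $\gamma_{ab}$ gives $\delta_1$. These vectors form a basis of the span of the $\delta_j$.
\end{proof}

\subsection{Probes and ties}
Let $V=\{1<\dots<n\}$ be a set of strands. Let $D_1,\dots,D_M,Y$ be consecutive sequences of moves on $V$ that together restore the order. We use the same letters for their matrices. Let $\kappa_\nu$ be the lowest strand after $D_\nu$, and put
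\[
p_\nu=D_1\cdots D_\nu\,\mathbf{e}_{\kappa_\nu},\qquad W=D_1\cdots D_MY .
\]

\begin{lemma}[Probes]\label{lem:probe}
Given $i_1,\dots,i_M\in V$, there is a network with additional strands $r_1,\dots,r_M$ and contacts $a_\nu:r_\nu\to\kappa_\nu$ whose system reduces at the origin to
\[
a_\nu\,(W^{-1}p_\nu)_i\qquad(1\le\nu\le M,\ i\ge i_\nu).
\]
The reduction keeps the $a_\nu$ and the variables of the given moves, and the degrees of its $\eta$'s are roots.
\end{lemma}

\begin{proof}
Start from the order $r_M<\dots<r_1<V$. For $\nu=1,\dots,M$, perform $D_\nu$, raise $r_\nu$ past $r_1,\dots,r_{\nu-1}$, and make the contact $a_\nu$. Perform $Y$. For $\nu=M,\dots,1$, raise $r_\nu$ past the strands $i<i_\nu$ of $V$, then lower it past them and past $r_{\nu-1},\dots,r_1$. Finally reverse the order of $V$ twice, and let $Y'$ be the matrix of these last moves.

All the raising moves of the $r_\nu$ are first crossings. The lowering of $r_\nu$ has the matrix that fixes the other basis vectors and sends
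\[
\mathbf{e}_{r_\nu}\mapsto\mathbf{e}_{r_\nu}+\sum_{\mu<\nu}c_{\nu\mu}\mathbf{e}_{r_\mu}+c_\nu ,
\]
where $c_\nu$ is a vector of variables supported on the strands $i<i_\nu$. The $(r_\mu,r_\nu)$ entry of $g$ is $c_{\nu\mu}$. Modulo these entries, the part of column $r_\nu$ in the rows $V$ is $a_\nu p_\nu+Wc_\nu$. The $V\times V$ block of $g$ is $WY'$. So the ideal is generated by the stated equations together with
\[
c_{\nu\mu},\qquad (c_\nu+a_\nu W^{-1}p_\nu)_i\ \ (i<i_\nu),\qquad (WY')_{ji}\ \ (i<j).
\]
Each of these has in its linear part a variable that is not kept and occurs in no other linear part. For $(WY')_{ji}$ it is the arrow $i\to j$ of the last reversal. We take them as the $\eta$'s.
\end{proof}

\begin{lemma}[Ties]\label{lem:tie}
Let $z_0$ and $z_0'$ be two contacts of a network, with arrows starting at the strands $\alpha_0$ and $\beta_0$. Let $d,d'\ge2$. Take new strands and variables
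\[
z_a:\alpha_a\to\alpha_{a-1}\quad(1\le a\le d+2),\qquad z'_a:\beta_a\to\beta_{a-1}\quad(1\le a\le d'+2),
\]
where $\alpha_{d+1}=\beta_{d'+1}$, $\alpha_{d+2}=\beta_{d'+2}$ and $z_{d+2}=z'_{d'+2}$. There is a larger network whose system reduces at the origin to the old system together with the monomials
\[
z_az_{a+1}\quad(0\le a\le d+1),\qquad z'_az'_{a+1}\quad(0\le a\le d'+1).
\]
The reduction keeps all old variables, and the degrees of its $\eta$'s are roots.
\end{lemma}

\begin{proof}
Assume that $z_0$ occurs before $z_0'$. Let $\alpha$ be the block of strands $\alpha_d<\dots<\alpha_1$, and define $\beta$ likewise. Start from the order $\alpha_{d+2}<\alpha_{d+1}<\beta<\alpha<(\text{old strands})$, and insert the following moves.
\begin{enumerate}
\item At the start, make the contacts $z'_{d'+1},z'_{d'},z'_{d'+2},z'_{d'+1}$.
\item Just before $z_0$, raise $\alpha$ until it is directly below $\alpha_0$. Replace $z_0$ by the sequence of contacts $z_1,z_0,z_2,z_1,\dots,z_d,z_{d-1}$. Lower $\alpha$ back, and then past $\beta$.
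\item Make the contacts $z_{d+1},z_d,z_{d+2},z_{d+1}$.
\item At $z_0'$, repeat (2) with the roles of $\alpha$ and $\beta$ exchanged. This restores the order of the new strands.
\end{enumerate}
Each new arrow $z$ has been used in two contacts. Call their variables $z$ and $z^*$. The four contacts of two consecutive new arrows alternate in time. The contact $z_0$ is the only old move between the two contacts of $z_1$, and similarly for $z_0'$. Each new pair of strands that crosses does so twice, so it carries one variable $c$, whose arrow starts at the initially lower strand.

No variable has an arrow from an old strand to a new one, so the old columns of $g$ are unchanged. Let $J$ be generated by the $c$'s, the sums $z+z^*$, and the monomials in the statement. Let $\mm$ be the ideal of the origin. We compute the new columns modulo $\mm J$. A path of length at least two that uses some $c$ lies in $\mm J$. So does a path of length at least three that begins with two consecutive arrows of one of the chains. If a path begins with $z_1$ or $z_1^*$ and continues with an old move other than $z_0$, then that move precedes both contacts. Such paths pair up into elements of $\mm\,(z_1+z_1^*)$, and likewise for $z_1'$.

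The remaining paths have length one, or follow two consecutive arrows of a chain. The former contribute $c$ or $z+z^*$. By alternation, the latter contribute $\pm z_az_{a+1}$ or $\pm z'_az'_{a+1}$ modulo $\mm J$. These contributions occupy distinct positions below the diagonal. By Nakayama's lemma the new equations generate $J$ near the origin. We take the $c$'s and the sums $z+z^*$ as the $\eta$'s.
\end{proof}

\section{Universality of Hilbert--Samuel coefficients}\label{sec:univ}

This section is devoted to the proof of the following theorem. The {\bf size} of a list of integer polynomials is the length of its description, with coefficients in binary and with degrees and exponents in unary.

\begin{theorem}\label{thm:main}
Let $f$ be a system of nonconstant polynomials in a positively graded ring $\mathbb{Z}[x_1,\dots,x_r]$, let $\tau=-1$, and let $k\ge0$. In time polynomial in $k$ and the size of $f$, one can compute permutations $v_a\le w_a$, integers $k_a\le k$, and rational numbers $\rho_a$ such that over every field
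\[
e_k(f)=\sum_a\rho_a\,e_{k_a}(v_a,w_a).
\]
Each $w_0w_a$ is a direct sum of two dominant permutations, and $\dim\N_{v_a,w_a}\ge k$.
\end{theorem}

\subsection{From polynomials to points and lines}\label{sub:plane}
Compute the $f_i$ by a sequence of homogeneous steps $x_c=x_a\pm x_b$ or $x_c=x_ax_b$, each introducing a new variable $x_c$. Say $f_i$ is computed as $x_{a(i)}$. Add a variable $x_0$ of degree zero, and a copy $y_a$ of every $x_a$. Let $f'$ be the system of bilinear forms
\[
x_ay_0-x_0y_a\ \ (a\ne0),\qquad (x_c-x_a\mp x_b)y_0\ \text{ or }\ x_cy_0-x_ay_b\ \ (\text{one for each step}),\qquad x_{a(i)}y_0 .
\]
Use the coordinates $x_a/x_0$ and $y_a/y_0$ at the fixed point $x_0=y_0=1$. Then $f'$ reduces to $f$, with the first two kinds of equations as the $\eta$'s. All these forms have positive degree, so Lemma \ref{lem:red} gives
\begin{equation}\label{eq:ff}
h_f=h_{f'}\prod[a]^{\pm1}
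\end{equation}
with explicit nonzero integers $a$.

We now compute $f'$ in the plane. A {\bf point} is a column vector and a {\bf line} is a row vector, both of length three. Each has a {\bf pivot} $\kappa\in\{1,2,3\}$, and a {\bf base value} $\mathbf{e}_\kappa$ or $\mathbf{e}_\kappa^*$. The pivot entry of a point is $1$. The {\bf join} of two points with different pivots is a line with the third pivot, required to be incident to both. The {\bf meet} of two lines is defined dually.

Start with the constant points $\mathbf{e}_1,\mathbf{e}_2,\mathbf{e}_3$ and their joins $L_1,L_2,L_3$, where $L_\kappa$ has pivot $\kappa$. For each $x_a$ take a line $A_a$ with pivot $1$ incident to $\mathbf{e}_3$, and let $Q_a$ be its meet with $L_3$. For each $y_b$ take a line $B_b$ with pivot $2$ incident to $\mathbf{e}_1$. When the incidences hold we have, up to scaling the lines,
\[
A_a=(1,x_a,0),\qquad Q_a=(-x_a,1,0)^T,\qquad B_b=(0,1,y_b).
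\]
Given the point $(\gamma,0,1)^T$, join it with $Q_a$, meet the result with $B_b$, join with $\mathbf{e}_2$, and meet with $L_2$. This yields $(\gamma+x_ay_b,0,1)^T$. Exchanging the roles of $Q_a$ and $\mathbf{e}_2$ yields $(\gamma-x_ay_b,0,1)^T$. Starting from $\mathbf{e}_3$, we thus construct a point $C_i=(f_i'(x,y),0,1)^T$ for each $i$.

Let $E$ be $3$ plus the largest degree of a variable or form of $f'$. A {\bf test} is a pair (line, point) with an integer {\bf level}. We use these tests:
\begin{itemize}
\item[(T1)] every line with each of $\mathbf{e}_1,\mathbf{e}_2,\mathbf{e}_3$, at level $0$;
\item[(T2)] every required incidence, at level $E$;
\item[(T3)] $(A_a,\mathbf{e}_2)$ at level $\deg x_a+1$, and $(B_b,\mathbf{e}_3)$ at level $\deg y_b+1$;
\item[(T4)] $(L_1,C_i)$ at level $\deg f'_i+3$.
\end{itemize}
Now regard all entries of the lines, and the non-pivot entries of the nonconstant points, as independent variables. The {\bf value} of a test is the product of its line and its point, divided by the pivot entry of the line. Write $\eta$ for the values of (T2), and $\bar x_a,\bar y_b$ for those of (T3).

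\begin{lemma}\label{lem:plane}
The pivot entries of the lines, together with $\eta,\bar x,\bar y$, are \'etale coordinates at the base values. In the local ring there, the value of $(L_1,C_i)$ is congruent to $f_i'(\bar x,\bar y)$ modulo $(\eta)$.
\end{lemma}

\begin{proof}
In (T2) and (T3), each nonconstant object is tested against exactly two earlier objects, and these have the other two pivots. The linear parts of the two values are the two non-pivot entries of the object, plus entries of earlier objects. So the Jacobian is unitriangular. The second claim is the computation above.
\end{proof}

\subsection{The system $\Sigma$}
Number the lines $1,\dots,n$, with pivots $\kappa(i)$. Let the tests be $(i_\nu,p_\nu)$ with levels $\varepsilon_\nu$, for $1\le\nu\le M$, listed so that tests with the same point are consecutive. Put
\[
\Delta=E+3,\qquad j_\nu=i_\nu\Delta+\varepsilon_\nu,\qquad N=\max_\nu j_\nu .
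\]
Let $X$ be an $n\times3$ matrix of variables with rows $X_i$. Let $\Sigma$ be the system consisting of
\begin{itemize}
\item[($\Sigma$1)] $a_\nu\,X_ip_\nu$, for $1\le\nu\le M$ and $i\ge i_\nu$;
\item[($\Sigma$2)] $b_j\,s_1\cdots s_j$, for $1\le j\le N$;
\item[($\Sigma$3)] the monomials of a tie between $s_j$ and $s_1$ for each $j>1$, and of a tie between $a_\nu$ and $b_{j_\nu}$ for each $\nu$.
\end{itemize}
The lengths $d,d'$ of the ties are chosen below.

\begin{proposition}\label{prop:sigma}
The system of some network reduces to $\Sigma$, with $\eta$'s whose degrees are roots.
\end{proposition}

\begin{proof}
For ($\Sigma$2), apply Lemma \ref{lem:probe} to strands $0<\dots<N$. Let all $D_\nu$ be empty, and let $Y$ be the sequence of contacts $0\to1,1\to2,\dots$ with variables $-s_1,-s_2,\dots$. Then $(W^{-1}\mathbf{e}_0)_j=s_1\cdots s_j$. The $j$-th probe has $i_j=j$, and its contact is $b_j$.

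For ($\Sigma$1), apply Lemma \ref{lem:probe} to strands $1<2<3<J_1<\dots<J_n$, where the $\nu$-th probe has threshold $J_{i_\nu}$. If test $\nu$ has the same point as test $\nu-1$, let $D_\nu$ be empty. Otherwise let $D_\nu$ reverse the lowest three strands twice, raise the pivot of the point to the third place, and lower it to the first. Let $Y$ restore the order and then reverse all strands twice.

Near the origin write $W^{-1}=bU$, with $b$ upper triangular and $U$ lower unitriangular. Replacing $W^{-1}$ by $U$ and dividing each point by its pivot entry does not change the ideal. Let $X$ be the block of $U$ in rows $J_1,\dots,J_n$ and columns $1,2,3$. The points and $X$ have independent differentials. This is because each point involves two new variables from the end of its $D_\nu$, and each entry of $X$ involves its own variable from the last reversal. Finally, let $P$ be the matrix formed by the three points that stand for $\mathbf{e}_1,\mathbf{e}_2,\mathbf{e}_3$. Replace $X$ by $XP$ and each point $p$ by $P^{-1}p$, normalized. This is a smooth map, and it makes these three points constant. We obtain ($\Sigma$1).

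Place one of these networks above the other and run them in turn. Then apply Lemma \ref{lem:tie} once for each tie. The reductions above keep the contact variables $a_\nu,b_j,s_j$, so they do not affect the monomials ($\Sigma$3).
\end{proof}

We now choose integer weights on the strands, and we set $\tau=1$. Put
\[
\omega(\kappa)=\kappa\quad(\kappa=1,2,3),\qquad\omega(J_i)=\kappa(i)-i\Delta,
\]
and weight the other strands of the two probe networks so that
\[
\deg s_j=-1,\qquad\deg b_j=j+1,\qquad\deg a_\nu=j_\nu+1 .
\]
The two ends $z_0,z_0'$ of each tie then have the same degree $\delta\notin\{0,1\}$. Choose the least even $d,d'\ge2$ with $\omega(\alpha_0)-d/2=\omega(\beta_0)-d'/2$. Weight the strands of the tie so that $z_a$ and $z_a'$ have degree $\delta$ for even $a$, and $1-\delta$ for odd $a$. By the choice of $d$ and $d'$, the two chains give the same weights to their two common strands.

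\begin{proposition}\label{prop:chart}
With this grading, $h_{f'}=h_\Sigma\prod[a]^{\pm1}$ for explicit nonzero integers $a$.
\end{proposition}

\begin{proof}
Let $\Upsilon$ be the set of generators $u$ of $\R(\Sigma)$ that come from ($\Sigma$2) and ($\Sigma$3). They have degree zero. Write $\doteq$ for equality up to a Laurent monomial in $\Upsilon$, and put $s=s_1$ and $b=b_N$. In a tie we have $z_az_{a+1}\doteq t$. So $z_a\doteq z_0$ for even $a$ and $z_a\doteq t/z_0$ for odd $a$. Since the two chains end in the same variable, $z_0\doteq z_0'$. Therefore
\[
s_j\doteq s,\qquad t\doteq s^Nb,\qquad b_j\doteq s^{N-j}b,\qquad a_\nu\doteq s^{N-j_\nu}b .
\]
Hence $t$ and all variables occurring in ($\Sigma$2) and ($\Sigma$3) lie in $\kk[s,b,\Upsilon^{\pm1}]$. Each of the $N-1+M$ ties has one more equation than it has new variables, so these variables and $t$ number $|\Upsilon|+2$. Thus $s$, $b$ and $\Upsilon$ are algebraically independent.

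Put $\tilde X_i=X_i/s^{i\Delta}$. The generator of $\R(\Sigma)$ coming from $a_\nu X_ip_\nu$ is
\begin{equation}\label{eq:gen}
a_\nu X_ip_\nu/t\ \doteq\ s^{(i-i_\nu)\Delta-\varepsilon_\nu}\,\tilde X_ip_\nu .
\end{equation}
The tests (T1) supply the entries of $\tilde X$, and the exponent in \eqref{eq:gen} is positive for $i>i_\nu$. So
\begin{equation}\label{eq:chart}
\R(\Sigma)[\Upsilon^{-1}]=\kk\big[\tilde X,\ p,\ s,\ \tilde X_{i_\nu}p_\nu/s^{\varepsilon_\nu}\ (1\le\nu\le M)\big][b,\Upsilon^{\pm1}].
\end{equation}

Take the $\tilde X_i$ as the lines of Section \ref{sub:plane}, and let $\zeta$ be the list of their pivot entries. Put
\[
x_a=\bar x_a/s^{\deg x_a+1},\qquad y_b=\bar y_b/s^{\deg y_b+1},\qquad\tilde\eta=\eta/s^E .
\]
Since $\bar x_a$, $\bar y_b$ and $s$ have degree $-1$, the elements $x_a,y_b$ have the same degrees as in $f'$. By bilinearity and homogeneity, $f_i'(\bar x,\bar y)=s^{\deg f'_i+2}f_i'(x,y)$. By Lemma \ref{lem:plane}, a test (T4) therefore adjoins $f_i'(x,y)/s$, up to a unit factor and multiples of $\tilde\eta$. Near the base values, the ring \eqref{eq:chart} is thus the base change of
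\begin{equation}\label{eq:target}
\kk[x,y,s,f'/s]\,[\zeta,\tilde\eta,b,\Upsilon^{\pm1}]
\end{equation}
along the \'etale coordinates of that lemma. The ring $\kk[x,y,s,f'/s]$ is $\R(f')$, with $s$ as its parameter of degree $-1$.

It remains to compare the generators of degree zero. In \eqref{eq:target} they are $\Upsilon$, $\zeta$, $x_0$ and $y_0$, since $\deg\tilde\eta\ge E-2>0$. In $\R(\Sigma)$, the variables of $\Sigma$ and $t$ all have nonzero degree. The generator \eqref{eq:gen} has degree
\[
\kappa(i)-\kappa(p_\nu)+\varepsilon_\nu-(i-i_\nu)\Delta,
\]
where $\kappa(p_\nu)$ is the pivot of $p_\nu$. This is negative for $i>i_\nu$. For $i=i_\nu$ it vanishes only for the tests that give $\zeta$, $x_0$ and $y_0$. So the two presentations have equally many generators of degree zero. Apply (K2) at the point where these generators equal $1$ and all others vanish. It shows that $\K_{f'}$ is $\K_\Sigma$ times an explicit product $\prod(1-q^a)^{\pm1}$ with all $a\ne0$. The two rings have the same dimension, so the net number of factors is the difference of the codimensions. This gives the stated form.
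\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The weights $\omega$ above are far from admissible. We reach them by interpolating twice, a standard device in counting complexity \cite{Val}. By \eqref{eq:ff}, Proposition \ref{prop:chart} and (E1), $e_k(f)$ is a linear combination of the numbers $e_i(\Sigma)$ with $i\le k$, taken at the weights $\omega$.

Let $\iota$ be a numbering of the $m$ strands by $1,\dots,m$. By (E2), $e_i(\Sigma)$ at the weights $\omega+\mu\iota$ is a polynomial in $\mu$ with a known degree bound. So its value at $\mu=0$ is a linear combination of its values at consecutive integers $\mu\ge2\max|\omega|+2$. For such $\mu$ no root equals $0$ or $\tau$. Let $f''$ be the Bott--Samelson system of the network in Proposition \ref{prop:sigma}. The equations of $\Sigma$ and $f''$, and the $\eta$'s of the reduction, all have roots as degrees. So Lemmas \ref{lem:red} and \ref{lem:net} give $h_\Sigma=h_{f''}\prod[a]^{\pm1}$ with all $a\ne0$. By (E1) we may pass to the numbers $e_i(f'')$ with $i\le k$, and then negate all degrees, so that $\tau=-1$.

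Now add $\mu'\,((j+1)m+1-a)$ to each weight $\omega_j(a)$ of $f''$. For $\mu'>2\max|\omega_j(a)|$ the new weights are admissible. If also $\mu'\ge k$, the variety of Lemma \ref{lem:KL} has dimension at least $k$. By (E2), the value of $e_i(f'')$ at $\mu'=0$ is a linear combination of its values at consecutive such $\mu'$. By Theorem \ref{thm:bs} these values have the form $e_i(v,w)$.

The numbers of tests, strands, moves and interpolation nodes, and the absolute values of all weights, are polynomially bounded. The $\rho_a$ are obtained from Lagrange interpolation coefficients and from the first $k+1$ Taylor coefficients of the products $\prod[a]^{\pm1}$. So everything is computed in polynomial time, and nothing depends on the field. \qed

\section{On combinatorial rules for multiplicities and $h$-polynomials}\label{sec:rules}

In this section we apply Theorem \ref{thm:main} to particular systems $f$. Constant terms can be absorbed into our linear combinations, because $e_0(w,w)=1$.

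\subsection{Multiplicities count solutions}
Let $f$ consist of $c$ nonzero forms of the same degree $\delta\ge1$ on a complex projective space. The {\bf projective degree} $d_i$ of the rational map $f$ is the intersection number of its graph with $i$ hyperplanes from the target and a complementary number from the source. We use the following formula \cite{Alu,Huh}. If $F$ is a form of degree at least two and $f$ lists its nonzero partial derivatives, then the complement of $\{F=0\}$ has Euler characteristic $\sum_i(-1)^id_i$. Its use in complexity theory is due to \cite{BCL}.

\begin{theorem}\label{thm:mult}
Let $V\subset\mathbb{C}^r$ be the zero set of a list of integer polynomials. In time polynomial in the size of the list, one can compute permutations $v_a\le w_a$ and rational numbers $\rho_a$ such that over $\mathbb{C}$
\[
\chi(V)=\sum_a\rho_a\mult_{v_a}(X_{w_a}).
\]
In particular, if $V$ is finite then this sum is the number of its points.
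\end{theorem}

\begin{proof}
Let the polynomials be $g_i(x)$, and consider the set $\{(x,y):\sum y_ig_i(x)\ne1\}$. Its fiber over $x$ has Euler characteristic $1$ if $x\in V$, and $0$ otherwise. The set is the complement of a projective hypersurface $\{F=0\}$, where $F$ is $x_0$ times the homogenization of $\sum y_ig_i-1$. So it suffices to express the projective degrees of a list $f$ as above.

Give all variables the degree $\mu\ge1$, so that each $u_i$ has degree $U=\delta\mu+1$. The Rees algebra $P=\bigoplus I^j$ is the bihomogeneous coordinate ring of the graph. It has codimension $c-1$ in $\kk[x,u]$. The value of $\K(P)/(1-q)^{c-1}$ at $q=1$ is its multidegree $\sum_id_i\mu^iU^{c-1-i}$. By \eqref{eq:Z},
\[
\K_f=(1-q^{-1})\,\K(P)+q^{-1}(1-q^U)^c,\qquad\text{so}\qquad e_0(f)=U^c-\sum_{i=0}^{c-1}d_i\,\mu^iU^{c-1-i}.
\]
The ratios $\mu/U$ are distinct for $\mu=1,\dots,c$, so these $c$ values of $e_0(f)$ determine the $d_i$ linearly. Now apply Theorem \ref{thm:main} with $k=0$.
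\end{proof}

A combinatorial rule, positive or signed, would ordinarily write the multiplicity as a difference of two $\#\mathsf{P}$ functions. Theorem \ref{thm:mult} shows what this would entail.

\begin{corollary}
If $\mult_v(X_w)$ over $\mathbb{C}$ is a difference of two $\#\mathsf{P}$ functions, then the number of complex solutions of any zero-dimensional system of integer polynomials can be computed in polynomial time with a $\#\mathsf{P}$ oracle.
\end{corollary}

To our knowledge this conclusion is neither proved nor refuted. So the corollary does not exclude a rule for multiplicities. It shows that finding one is at least as hard as the general counting problem.

\subsection{Hilbert polynomials of projective schemes}
The next proof uses the standard example of an ideal that differs from its Ratliff--Rush closure.

\begin{theorem}\label{thm:hilb}
Let $J\subset\kk[x_1,\dots,x_r]$ be generated by a list of forms with integer coefficients. Each coefficient of the Hilbert polynomial of $\kk[x]/J$ is a rational linear combination of numbers $e_k(v,w)$ with $k\le\dim\N_{v,w}$. The combination is computed in polynomial time and does not depend on $\kk$.
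\end{theorem}

\begin{proof}
Adjoin variables $a,b$ of degree one. Let $f^\circ=(a^4,a^3b,ab^3,b^4)$, and let $f$ consist of $f^\circ$ and the generators of $J$ multiplied by $a^2b^2$. Let $I^\circ\subset I$ be the ideals they generate. For $j\ge2$ we have $(I^\circ)^j=(a,b)^{4j}=I^j$. Moreover $I/I^\circ\cong a^2b^2J$, with $a$ and $b$ acting by zero. So \eqref{eq:Z} gives
\[
Z_{f^\circ}-Z_f=(1-q)\,\K(I/I^\circ)=q^4(1-q)^3\big(1-\K(\kk[x]/J)\big).
\]
The Hilbert polynomial depends linearly on the first $r$ Taylor coefficients of $\K(\kk[x]/J)$ at $q=1$. Since $Z_f=h_f/\prod_i[\deg f_i+1]$, these are affine combinations of the $e_k(f)$ and $e_k(f^\circ)$ with $k\le r+2$. Apply Theorem \ref{thm:main}.
\end{proof}

Computing the Hilbert polynomial of a homogeneous ideal is $\mathsf{PSPACE}$-hard \cite{BL,May}. This gives the following.

\begin{corollary}
Computing the Hilbert--Samuel polynomial of $X_w$ at $v$ over $\mathbb{C}$ is $\mathsf{PSPACE}$-hard under polynomial-time Turing reductions.
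\end{corollary}

\subsection{The conjectures of Li and Yong}
We need two known results. First, a Cohen--Macaulay local ring satisfies $e_1\le\binom{e_0}2$ \cite{Kir,RV}. Second, Mayr and Meyer \cite{MM} construct, for each $r$, a list of $O(r)$ relations between monomials of bounded degree in $O(r)$ variables, with the following property. There are variables $S,F,C,B$ such that the only monomials congruent to $SC$ and divisible by $S$ or $F$ are $SC$ and $FCB^e$, where $e=2^{2^r}$.

\begin{lemma}\label{lem:MM}
There are two homogeneous ideals, with integer generators of size polynomial in $r$, whose Hilbert polynomials differ by a constant that is at least $2^{2^r}$, over every field.
\end{lemma}

\begin{proof}
Let $J_1$ be generated by the binomials of the Mayr--Meyer relations, by $S$, and by $FCx$ for every variable $x\ne B$. Let $J_2=J_1+(FC)$. Then $J_2/J_1$ is spanned by the monomials $FCB^i$, and $FCB^e\in J_1$.

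Suppose that $i<e$ and that $FCB^i$ is congruent to a monomial $\sigma$ divisible by $S$ or $F$. Then $\sigma B^{e-i}$ is congruent to $SC$ and divisible by $B$. So it equals $FCB^e$, and $\sigma=FCB^i$. Hence the $FCB^i$ with $i<e$ lie in distinct congruence classes, none of which contains a multiple of a monomial generator of $J_1$. Thus $\dim_\kk J_2/J_1=e$.

Homogenize the generators with a new variable $x_0$. The quotient of the two resulting ideals is a cyclic graded module over $\kk[B,x_0]$ whose dehomogenization is $J_2/J_1$. So it has Krull dimension one and degree at least $e$.
\end{proof}

\begin{theorem}\label{thm:neg}
There is an $\epsilon>0$ such that, over every field and for all large $n$, there exist $v\le w$ in $S_n$ for which $H_{v,w}(q)$ has a negative coefficient and degree at least $2^{2^{n^\epsilon}}$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:hilb} to the ideals of Lemma \ref{lem:MM}. The resulting combinations have polynomially many terms, with coefficients of polynomial bit length. So there are $v\le w$ in $S_n$ and $k\le n^2$ such that
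\begin{equation}\label{eq:big}
n\le r^{O(1)},\qquad |e_k(v,w)|\ge2^{\,2^r-r^{O(1)}} .
\end{equation}
Write $H_{v,w}(q)=\sum_{j\le D}H_jq^j$ with $H_D\ne0$, so that $e_k(v,w)=\sum_j\binom jkH_j$. Since $\dim\mm^j/\mm^{j+1}\le(j+1)^{n^2}$, we have $|H_j|\le(2D+2)^{n^2}$. Hence $|e_k(v,w)|\le(2D+2)^{2n^2+1}$. Together with \eqref{eq:big}, this gives $D\ge2^{2^{r/2}}$ for large $r$.

By Lemma \ref{lem:KL}, $\N_{v,w}$ is a complete intersection of at most $n^2$ hypersurfaces of degree at most $n$. So it is Cohen--Macaulay, and $e_0(v,w)\le n^{n^2}$ by B\'ezout's theorem. If all $H_j$ were nonnegative, we would have
\[
D\le\sum_jjH_j=e_1(v,w)\le\binom{e_0(v,w)}{2}\le n^{2n^2},
\]
which is false for large $r$. Finally, $H_{v,w}$ is unchanged under the inclusion $S_n\subset S_{n+1}$. So the statement holds for all large $n$.
\end{proof}

Since $H_{w,w}(q)=1$, a negative coefficient also violates upper semicontinuity.

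\begin{corollary}
Both the nonnegativity conjecture and the semicontinuity conjecture of Li and Yong \cite[Conjecture 1.1]{LY11} are false over every field. Moreover, $H_{v,w}(q)$ is not a signed generating function for any family of objects of size polynomial in $n$, with a statistic computable in polynomial time.
\end{corollary}

\begin{proof}
Only the last claim remains. Such a statistic has polynomially many digits, while $\deg H_{v,w}$ can have $2^{n^\epsilon}$ binary digits.
\end{proof}

\end{document}
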